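# Wach modules with two legs and the crystalline Breuil–Mézard conjecture for reductive groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we prove the crystalline case of the geometric Breuil–Mézard conjecture for unramified reductive groups, in all regular Hodge–Tate weights, under a mild condition on $p$. We also compute the dimension of the reduced Emerton–Gee stack of such a group. Both arguments are local, and uniform in the group.

### 1.1. Motivation

Emerton and Gee [EG23] construct a moduli stack $\mathcal X$ of étale $(\varphi,\Gamma)$-modules whose versal rings are the lifting rings of local Galois representations. For each regular Hodge type $\mu$, the crystalline representations of type $\mu$ form a closed substack, and its special fibre defines a top-dimensional cycle $Z(\mu)$ on $\mathcal X_{\rm red}$.

There are infinitely many $\mu$ and only finitely many components, so the $Z(\mu)$ satisfy many linear relations. The geometric form [EG23, Conj. 8.2.2] of the Breuil–Mézard conjecture [BM02] predicts that they satisfy every relation which holds among the mod $p$ reductions of the corresponding algebraic representations of $\mathrm{GL}_n(\mathcal O_K)$. Equivalently, they should all be assembled from finitely many cycles $Z_\sigma$ indexed by Serre weights. These cycles are expected to govern the weight part of Serre's conjecture [GK14, GHS18]. Feng and Le Hung [FLH] have extended the conjecture to unramified groups.

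For a general group neither a $p$-adic Langlands correspondence nor a patching argument is available, and the known local models require the weights to be small compared with $p$. We show that the relations nevertheless have a simple geometric source.

### 1.2. Our main theorems

Let $K/\mathbf Q_p$ be a finite unramified extension with residue field $k$, and let $G$ be a connected reductive group over $\mathcal O_K$. Let $H$ be its dual group over a coefficient ring $\mathcal O$, with Borel subgroup $B$ and Weyl group $W$. Let $r$ be the degree over $K$ of the splitting field of $G$, and put $d=[K:\mathbf Q_p]\dim H/B$. Let $\mathcal X$ be the Emerton–Gee stack of $G$.

For a regular Hodge type $\mu$ and a mod $p$ parameter $\bar\rho$, let $R^\mu_{\bar\rho}$ be the crystalline lifting ring of type $\mu$ [Kis08, BG19]. The cycle $Z(\mu)$ is the $d$-dimensional cycle on $\mathcal X_{\rm red}$ which pulls back to $[\operatorname{Spec}R^\mu_{\bar\rho}/\varpi]$ for every $\bar\rho$.

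Suppose that the derived group of $G$ is simply connected, and fix a weight $\eta$ pairing to $1$ with each simple coroot. Let $V_{\mu-\eta}$ be the irreducible algebraic representation of $\operatorname{Res}_{K/\mathbf Q_p}G$ of highest weight $\mu-\eta$. A *Serre weight* $\sigma$ is an irreducible $\overline{\mathbf F}_p$-representation of $G(k)$. We write $n_\sigma(\mu)$ for its multiplicity in the reduction of a $G(\mathcal O_K)$-stable lattice in $V_{\mu-\eta}$.

**1.2.1. Theorem** (Theorem 5.2.2). *Suppose that the derived group of $G$ is simply connected, and that either $p\nmid r|W|$ or $G=\mathrm{GL}_n$. There are unique $d$-dimensional cycles $Z_\sigma$ on $\mathcal X_{\rm red}$ such that*
$$Z(\mu)=\sum_\sigma n_\sigma(\mu)\,Z_\sigma$$
*for every regular Hodge type $\mu$.*

There is no bound on $\mu$ and no genericity hypothesis. The theorem applies, for example, to $\mathrm{GSp}_4$ for $p\ge3$, to $G_2$ and $F_4$ for $p\ge5$, and to $E_8$ for $p\ge11$. For $\mathrm{GL}_n$ it gives [EG23, Conj. 1.7.2] for unramified $K$ and every $p$. Pulling back to lifting rings and taking Hilbert–Samuel multiplicities gives the numerical conjecture.

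**1.2.2. Corollary.** *Under the same hypotheses, for each $\bar\rho$ there are integers $e_\sigma(\bar\rho)$ such that $e(R^\mu_{\bar\rho}/\varpi)=\sum_\sigma n_\sigma(\mu)e_\sigma(\bar\rho)$ for all regular $\mu$.*

The hypothesis on $p$ is used only to ensure that $\dim\mathcal X_{\rm red}\le d$. For $\mathrm{GL}_n$ this is one of the main results of [EG23]. In general it is our second theorem.

**1.2.3. Theorem** (Corollary 4.4.1). *If $p\nmid r|W|$, then $\dim\mathcal X_{\rm red}=d$.*

### 1.3. Wach modules with two legs

To explain the proof, take $K=\mathbf Q_p$ and $G$ split. Up to torsion, the relations among the reductions of the $V_\lambda$ are generated by one rule: a character $z=\sum z_\nu e^\nu$ has the same reduction as $z^{(p)}=\sum z_\nu e^{p\nu}$. So we must show that the crystalline cycles obey this rule. The simplest instance, for $\mathrm{GL}_2$, is
$$Z(2,0)=Z(p+1,0)-Z(p,1).$$

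A crystalline representation corresponds to a Wach module. This is a $\Gamma$-equivariant shtuka on a disc, with one leg at a point $D$. The preimage $\varphi^{-1}(D)$ consists of $p$ points which $\Gamma$ permutes cyclically, and we allow a second leg there, of "type $z$". In characteristic zero a partial Frobenius moves the second leg onto the first, so that it contributes $z$. In characteristic $p$ the $p$ points collide, so that it contributes $z^{(p)}$.

To turn this into a proof, we construct an algebraic stack over $\mathcal O$ of Wach modules with two legs. It is the intersection of a Hecke correspondence with the graph of Frobenius. We have no control over this intersection in characteristic $p$. However, the Hecke correspondence itself has the expected dimension in all weights, and its top-dimensional cycles can be computed by equivariant localization. We prove the required identity there, and transport it to $\mathcal X_{\rm red}$ by a refined Gysin map. The result is an identity modulo rational equivalence, which Theorem 1.2.3 turns into an equality of cycles.

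### 1.4. Further questions

We do not treat nontrivial inertial types, semistable representations, or ramified $K$. We also do not prove that the $Z_\sigma$ are effective. Since the crystalline identities determine the $Z_\sigma$, they are the only possible cycles in the more general conjectures. It would be natural to try to replace the cyclotomic disc by the logarithmic prismatization of $\mathcal O_K$.

### 1.5. Previous work

For $\mathrm{GL}_2(\mathbf Q_p)$ the conjecture is due to Kisin, Paškūnas, Hu–Tan, Sander and Tung; see [EG23, §8.5]. Global methods give the case of minimal weight for $\mathrm{GL}_2$ [GK14] and $\mathrm{GL}_3$ [BLL], and the case of very generic tame types for $\mathrm{GL}_n$ [LLLM23].

For general unramified groups, Feng and Le Hung [FLH] treat tame types which are generic relative to the weight; this excludes the trivial type. For crystalline representations of split groups, Bartlett [Bar] proved one inequality, and Pham–Yin [PY] proved the equality, when the weights are roughly at most $p$. They allow $K$ to be ramified. In all of these higher rank results the weights are bounded in terms of $p$.

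The stack $\mathcal X$ for general groups is due to Lin [Lin1] and Min [Min]. Lin has studied its dimension for classical groups [Lin2], and has a computational approach for other groups [Lin3]. The general dimension formula is recorded as an expectation in [FLH, §1.2].

We take the use of equivariant localization from [FLH]; it is also used in [PY]. Resolving a lifting ring by a space of lattices is Kisin's method [Kis08], applied to Wach modules in [BV]. Our truncation argument is modelled on [PR09]. Partial Frobenius maps are due to Drinfeld (see [Laf18]). Our Hecke space is a variant of the affine Steinberg variety of [BFM05], and cyclic orbits of $p$ legs are used to study Frobenius twists in [Lon21].

### 1.6. An outline of the paper

Section 2 constructs the stack of Wach modules and relates it to $\mathcal X$. Section 3 computes with cycles on the Hecke space. Section 4, which is independent of Section 3, bounds the dimension of $\mathcal X_{\rm red}$. Section 5 deduces Theorem 1.2.1.

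### 1.7. Notation and conventions

**Groups.** The coefficient field $E/\mathbf Q_p$ is finite and sufficiently large, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. We fix a pinning of $H$, with torus $T$, and write $X=X_*(T)$ and $\mathfrak h=\operatorname{Lie}H$. Geometric Frobenius acts on $H$ by a pinned automorphism $\theta$, and ${}^LG=H\rtimes\langle\theta\rangle$. A *parameter* is a continuous homomorphism $G_K\to{}^LG(A)$ lifting the natural map to $\langle\theta\rangle$.

Outside Section 4 we replace $G$ by its Weil restriction to $\mathbf Z_p$, which is harmless by Shapiro's lemma. Thus $K=\mathbf Q_p$, $d=\dim H/B$, and Hodge types are dominant elements of $X$.

Put $A_\mu=\sum_{w\in W}\operatorname{sgn}(w)e^{w\mu}$. The $A_\mu$ with $\mu$ regular dominant form a $\mathbf Z$-basis of the $\mathbf Z[X]^W$-module $\mathbf Z[X]^{\rm sgn}$ of antisymmetric elements.

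We normalize Hodge types by the relative position in Proposition 2.1.1. Other conventions replace $\mu$ by $-w_0\mu$ or by $\theta^j\mu$. Theorem 5.1.1 is invariant under these substitutions, so the choice does not matter.

**Cycles.** Chow groups of quotient stacks are those of [EdG98a], graded by stack dimension. We write $\operatorname{sp}$ for specialization from $E$ to $\mathbf F$. It commutes with flat pullback, proper pushforward and refined Gysin maps [Ful98, §20.3].

A subscript "loc" denotes the tensor product with the fraction field of $\mathrm{CH}_T^*(\mathrm{pt})$. If a $T$-scheme $Q$ has finitely many fixed points, all rational, then their classes form a basis of $\mathrm{CH}^T_*(Q)_{\rm loc}$ [EdG98b].

## 2. Moduli stacks of Wach modules

In this section we construct a stack $\mathcal W$ of finite type over $\mathcal O$. Its generic fibre is elementary, and its $p$-adic completion is proper over $\mathcal X$.

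### 2.1. The cyclotomic disc

Let $\mathbf Z_p^\times$ act on $\mathbf Z_p[[q-1]]$ by $q\mapsto q^a$, and let $\varphi(q)=q^p$. Let $\Delta$ be the torsion subgroup of $\mathbf Z_p^\times$. Its ring of invariants is $\mathbf Z_p[[x]]$, where $x=\prod_{a\in\Delta}(q^a-1)$. Fix a topological generator $\gamma$ of $\Gamma=\mathbf Z_p^\times/\Delta$.

Put $\mathbf p=p$ if $p$ is odd, and $\mathbf p=4$ if $p=2$. Let $\xi_0,\xi_1,\xi_2\in\mathbf Z_p[x]$ be the monic separable polynomials whose zeros are the images of, respectively, the $(\mathbf p/p)$th roots of unity, the primitive $\mathbf p$th roots of unity, and the primitive $p\mathbf p$th roots of unity. Modulo $p$ they are $x^c$, $x$ and $x^p$, where $c=1$ if $p$ is odd and $c=2$ if $p=2$. The following properties are immediate.

- **(D1)** $\varphi(x)\equiv x^p \pmod p$, $\ \varphi(\xi_0)\in(\xi_0\xi_1)$, and $(\varphi(\xi_1))=(\xi_2)$.
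- **(D2)** $\gamma$ preserves each ideal $(\xi_i)$, acts trivially modulo $\xi_0\xi_1$, and permutes the $p$ zeros of $\xi_2$ cyclically.
- **(D3)** At each zero of $\xi_0\xi_1$ (resp. $\xi_2$) there is a formal coordinate $t$ over $E$, namely a power of $\log q$, which $\gamma$ (resp. $\gamma^p$) multiplies by a scalar that is not a root of unity.

Let $\mathcal O'$ be the ring of integers in a finite extension of $E$. A *Wach module* is a finite free $\mathcal O'[[x]]$-module $\mathfrak M$ with a semilinear action of $\gamma$ which is trivial modulo $\xi_0$, and an equivariant isomorphism $\varphi^*\mathfrak M[1/\xi_1]\cong\mathfrak M[1/\xi_1]$. Here and below, an action of $\gamma$ which is trivial modulo $x$ extends continuously to $\Gamma$, by [EG23, App. D].

**2.1.1. Proposition.** *Passage to the associated étale $(\varphi,\Gamma)$-module gives a tensor equivalence between Wach modules and $\mathcal O'$-lattices in crystalline representations of $G_{\mathbf Q_p}$. The relative position of $\varphi^*\mathfrak M$ and $\mathfrak M$ at $\xi_1$ is given by the Hodge filtration, compatibly with tensor products.*

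*Proof.* The corresponding statement over $\mathcal O'[[q-1]]$ is Berger's theorem [Ber04, §III.4]; see also [KR09, Cor. 3.3.8]. It concerns modules $\mathfrak N$ on which $\mathbf Z_p^\times$ acts trivially modulo $q-1$, and whose Frobenius is an isomorphism away from $(q^p-1)/(q-1)$.

Put $\mathfrak N'=\mathfrak N$ if $p$ is odd, and $\mathfrak N'=\varphi^*\mathfrak N$ if $p=2$. Then $\mathbf Z_p^\times$ acts trivially on the fibres of $\mathfrak N'$ above the zeros of $\xi_0$, and its Frobenius is an isomorphism away from $\xi_1$.

Every $\mathfrak N'$ with these properties arises from a unique $\mathfrak N$. This needs proof only for $p=2$. In that case the completion of $\mathfrak N'[1/2]$ at $q=-1$ is the constant $\mathbf Z_2^\times$-module on its fibre. Its stable modifications correspond to filtrations of this fibre, and so do the stable modifications of $\varphi^*\mathfrak N'$ along $q^2+1=0$. Hence there is a unique modification $\mathfrak N$ of $\mathfrak N'$ at $q=-1$ with $\varphi^*\mathfrak N=\mathfrak N'$.

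Finally, $\mathcal O'[[q-1]]$ is ramified over $\mathcal O'[[x]]$ in codimension one only at the zeros of $\xi_0$. There the inertia groups act trivially on the fibres of $\mathfrak N'$. So $\mathfrak N'$ descends in codimension one, and therefore descends to the reflexive, hence free, module $(\mathfrak N')^\Delta$. ∎

### 2.2. The stack $\mathcal X$

Fix an embedding ${}^LG\subset\mathrm{GL}_N$ over $\mathcal O$, and let $J$ be the image of $\theta$. Let $R$ be an $\mathcal O$-algebra in which $p$ is nilpotent. A point of $\mathcal X(R)$ is a rank $N$ projective étale $(\varphi,\Gamma)$-module $M$ over $R((x))$, together with a section $s$ of $\operatorname{Isom}(R((x))^N,M)/H$ satisfying $\gamma(s)=s$ and $\varphi(s)=sJ$.

Put $F=\theta\circ\varphi$. In a basis lying in $s$, the matrices of $\gamma$ and $\varphi$ are $g$ and $aJ$, where $g,a\in H(R((x)))$ and
$$aF(g)=g\gamma(a).\tag{2.2.1}$$
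A change of basis acts by
$$b\cdot(g,a)=\bigl(bg\gamma(b)^{-1},\ baF(b)^{-1}\bigr).\tag{2.2.2}$$

The scheme $\mathrm{GL}_N/H$ is affine, so we may embed it equivariantly as a closed subscheme of a representation $\mathbf V$ of $\mathrm{GL}_N\times\langle J\rangle$. Twisting its Frobenius by $J^{-1}$ makes $\mathbf V(M)$ an étale $(\varphi,\Gamma)$-module. Then $s$ is a morphism from the unit object to $\mathbf V(M)$ which lands in the given closed subscheme.

**2.2.3. Lemma.** *The stack $\mathcal X$ is a Noetherian formal algebraic stack with affine diagonal, and $\mathcal X_{\rm red}$ is of finite type over $\mathbf F$. Its points over a finite local $\mathcal O$-algebra form the groupoid of parameters, and the universal lifting rings $R^\square_{\bar\rho}$ are versal rings for it.*

*Proof.* Morphisms of étale $\varphi$-modules are represented by affine schemes of finite presentation [EG21, Prop. 5.4.8]. The remaining conditions on $s$ are closed [EG23, App. B]. So $\mathcal X$ is affine and of finite type over the stack of rank $N$ étale $(\varphi,\Gamma)$-modules, and the first sentence follows from [EG23, Thm. 1.2.1, §3.2]. The second follows as in [EG23, §3.6], since Fontaine's equivalence is compatible with the formation of $\mathbf V(M)$. ∎

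### 2.3. Wach modules with two legs

For any $\mathcal O$-algebra $R$, put $R^+=\varprojlim_j R[x]/(\xi_0\xi_1\xi_2)^j$. By (D1) and (D2), $\varphi$ and $\gamma$ act on $R^+$. If $R$ is $p$-adically complete, then $R^+=R[[x]]$.

Let $L^+(R)=H(R^+)$. For a monomial $f$ in the $\xi_i$, let $L^+_f$ be the kernel of reduction modulo $f$. Then $H_f=L^+/L^+_f$ is a smooth affine group scheme over $\mathcal O$.

Fix a large integer $m$. Let $L^{\le m}(R)$ be the set of $a\in H(R^+[1/\xi_1\xi_2])$ such that $a$ and $a^{-1}$ have entries in $(\xi_1\xi_2)^{-m}R^+$. For such $a$,
$$aL^+_{f(\xi_1\xi_2)^{2m}}a^{-1}\subset L^+_f.\tag{2.3.1}$$
The quotient $\mathrm{Gr}=L^+\backslash L^{\le m}$ is a bounded part of a Beilinson–Drinfeld Grassmannian, and is projective over $\mathcal O$.

**2.3.2. Definition.** The stack $\mathcal W$ is the quotient by $L^+$, acting through (2.2.2), of the space of pairs $(g,a)\in L^+_{\xi_0}\times L^{\le m}$ satisfying (2.2.1).

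From now on put
$$f=\xi_0^{4m+1}\xi_1^{2m+1}\xi_2,\qquad f'=f(\xi_1\xi_2)^{2m}.$$
By (D1), $\varphi(f)\in(f'\varphi(\xi_2))$. Together with (2.3.1), this shows that $\operatorname{Ad}(a)\circ F$ preserves $L^+_{f^j}$ for all $j\ge1$. We may therefore define a finite type $\mathcal O$-scheme with an action of $H_f$ by
$$\mathcal S=\{(g,a)\in(L^+_{\xi_0}/L^+_f)\times(L^+_f\backslash L^{\le m}):\ aF(g)\gamma(a)^{-1}g^{-1}\in L^+_f\}.$$

**2.3.3. Proposition.** *The natural map $\mathcal W\to[\mathcal S/H_f]$ is an isomorphism.*

*Proof.* Since $R^+$ is $f$-adically complete, it suffices to show that a solution of (2.2.1) modulo $L^+_{f^j}$ lifts to a solution modulo $L^+_{f^{j+1}}$, uniquely up to unique isomorphism.

Let $\Lambda=\mathfrak h\otimes f^jR^+/f^{j+1}R^+$. It carries the commuting operators $\Phi=\operatorname{Ad}(a)F$ and $\Psi=\operatorname{Ad}(g)\gamma$. Multiplying $a$ and $g$ on the left by $\alpha,\beta\in\Lambda$ changes the error in (2.2.1) by $(1-\Psi)\alpha-(1-\Phi)\beta$. A change of basis by $b\in\Lambda$ gives $(\alpha,\beta)=((1-\Phi)b,(1-\Psi)b)$. So we must show that the Koszul complex $\Lambda\to\Lambda^2\to\Lambda$ of $1-\Phi$ and $1-\Psi$ is acyclic. It is a complex of finite free modules, so we may assume that $R$ is a field.

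In characteristic $p$, the operator $\Phi$ raises the $x$-adic order, because $\varphi(f)\in(f'\varphi(\xi_2))$. Hence it is nilpotent.

In characteristic zero, write $\Lambda=\Lambda_0\oplus\Lambda_1\oplus\Lambda_2$, with $\Lambda_i$ supported on the zeros of $\xi_i$. By (D1), $\Phi(\Lambda_1)\subset\Lambda_2$ and $\Phi(\Lambda_2)=0$. On the quotient $\Lambda_0$ the operator $1-\Psi$ is invertible, by (D3) and the congruence $g\equiv1\pmod{\xi_0}$. In both cases the complex is acyclic. ∎

Inverting $x$ defines a morphism $\pi$ from the $p$-adic completion of $\mathcal W$ to $\mathcal X$.

**2.3.4. Lemma.** *The morphism $\pi$ is representable and proper.*

*Proof.* Its fibre over $(M,s)$ classifies projective lattices $\mathfrak M\subset M$ of bounded height such that $(\gamma-1)\mathfrak M\subset\xi_0\mathfrak M$ and $s\in\mathbf V(\mathfrak M)$. The lattices of bounded height form a proper space [EG21, Thm. 5.4.11]. The other two conditions are closed, as in [EG23, §3.3]. ∎

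Let $\mathcal W^\sharp$ classify two points of $\mathcal W$ together with an isomorphism $b$ between them over $R^+[1/\xi_1]$, such that $b^{\pm1}$ has entries in $\xi_1^{-m}R^+$. Each projection $\mathrm{pr}_i:\mathcal W^\sharp\to\mathcal W$ exhibits $\mathcal W^\sharp$ as a closed substack of a bundle of bounded Grassmannians, and so is projective. On special fibres we have
$$\pi\circ\mathrm{pr}_1\cong\pi\circ\mathrm{pr}_2.\tag{2.3.5}$$

### 2.4. The generic fibre

If $R$ is an $E$-algebra, then $R^+$ is a product of three factors, supported at the zeros of $\xi_0$, $\xi_1$ and $\xi_2$. We write $g=(g_0,g_1,g_2)$ for elements, and use superscripts $(i)$ for the factors of spaces. By (D1), $F(g)_0$ and $F(g)_1$ depend only on $g_0$, while $F(g)_2$ depends only on $g_1$.

At a zero of $\xi_0\xi_1$, property (D3) has two consequences.

- **(a)** For $1\le j\le\infty$, the map $b\mapsto b^{-1}\gamma(b)$ is a bijection from $\ker(H(R[t]/t^j)\to H(R))$ to itself, and $H(R[t]/t^j)^\gamma=H(R)$.
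- **(b)** The fixed points of $\gamma$ on the affine Grassmannian are those of loop rotation. They form the disjoint union, over dominant $\mu$, of the partial flag varieties $\mathrm{Fl}_\mu=t^\mu H$.

**2.4.1. Proposition.** *The reduced generic fibre of $\mathcal W$ is the closed substack, defined by the bound $m$, of the disjoint union over dominant $\mu,\lambda$ of stacks*
$$\mathcal W^{\mu,\lambda}=[(H\times\mathrm{Fl}_\mu\times\mathrm{Fl}_\lambda)/H].$$
*At a point $(a_0,y,y')$, the element $a$ has relative position $\mu$ at $\xi_1$, and it has no pole at $\xi_2$ if and only if $y=y'$.*

*If $m$ is large in terms of $\mu$ and $\lambda$, then $\mathrm{pr}_1$ has a section over $\mathcal W^{\mu,\lambda}$ whose composite with $\mathrm{pr}_2$ is $(a_0,y,y')\mapsto(a_0,y',y')$.*

*Proof.* By (a) we can make $g_0=1$. Then $a_0$ is constant, as are the remaining changes of basis at $\xi_0$. If $p=2$, we use one of these to make $a=1$ at the second zero of $\xi_0$. This leaves an element $a_0\in H$ and a residual action of $H$.

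At $\xi_1$, equation (2.2.1) now reads $g_1=a_1\gamma(a_1)^{-1}$. It says that the class $y=[a_1]$ is fixed by $\gamma$. At $\xi_2$, it says in the same way that $[a_2F(a_1)]$ is fixed by $\gamma$. By (D1)–(D3), $F$ is a bijection from the fixed points at $\xi_1$ to those at $\xi_2$. So $[a_2F(a_1)]=F(y')$ for a unique fixed point $y'$. Together with (b), this proves the first part.

For the second part, choose locally a representative $a_1'$ of $y'$, and let $b=(1,a_1'a_1^{-1},1)$. Then $b\cdot(g,a)$ has Frobenius $(a_0,\ a_1',\ a_2F(a_1)F(a_1')^{-1})$, whose last entry has no pole. This is the point $(a_0,y',y')$. ∎

For $\mu$ regular, let $\mathcal W^\mu_E\subset\mathcal W^{\mu,\mu}$ be the locus $y=y'$. It is smooth and irreducible of dimension $d$. Let $\mathcal W^\mu$ be its closure in $\mathcal W$.

### 2.5. The crystalline cycles

Define $Z(\mu)=\pi_*[\mathcal W^\mu_{\mathbf F}]$. The next result shows that this is the cycle of Section 1.2. In particular, it does not depend on $m$.

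**2.5.1. Proposition.** *For every $\bar\rho$, the pullback of $Z(\mu)$ to $\operatorname{Spec}R^\square_{\bar\rho}$ is $[\operatorname{Spec}R^\mu_{\bar\rho}/\varpi]$.*

*Proof.* The fibre product $\mathcal W^\mu\times_{\mathcal X}\operatorname{Spf}R^\square_{\bar\rho}$ is proper over $\operatorname{Spf}R^\square_{\bar\rho}$, and inherits an ample line bundle from the affine Grassmannian. It is therefore the completion of a projective $R^\square_{\bar\rho}$-scheme $\mathcal K$. The completed local rings of $\mathcal K$ at closed points are versal rings for $\mathcal W^\mu$. Hence $\mathcal K$ is reduced and $\mathcal O$-flat.

Let $\rho$ be a lift over $\mathcal O'$, corresponding to $(M,s)$. A point of $\mathcal K(\mathcal O')$ above $\rho$ is a Wach module $\mathfrak M\subset M$, with $s\in\mathbf V(\mathfrak M)$, of relative position $\mu$. By Proposition 2.1.1 there is at most one such point, and there is none unless $\rho$ is crystalline of type $\mu$.

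Conversely, suppose that $\rho$ is crystalline of type $\mu$, with Wach module $\mathfrak M$. Then $\mathbf V(\mathfrak M)$ is the Wach module of $\mathbf V(M)$, and full faithfulness gives $s\in\mathbf V(\mathfrak M)$. So such a point exists.

Thus $\mathcal K\to\operatorname{Spec}R^\mu_{\bar\rho}$ is a proper morphism of reduced $\mathcal O$-flat schemes which is bijective on $\overline E$-points. It is therefore birational, and pushes the divisor of $\varpi$ forward to the divisor of $\varpi$. The proposition follows by flat base change, since versal morphisms to finite type algebraic stacks are effective and flat. ∎

## 3. Cycles on the Hecke space

In this section we write $\mathcal W$ as an intersection, and construct classes on it from cycles on a simpler space. Whenever $\mu$ and $z$ have been fixed, $m$ is taken to be large in terms of them.

### 3.1. The trace of a cycle

Let $Y=L^+_{\xi_0\xi_1}/L^+_{f'}$. This is a smooth affine $\mathcal O$-scheme, and we write $\dim Y$ for its relative dimension. The *Hecke space* is the closed subscheme
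$$\mathcal H=\{(h,[a])\in Y\times\mathrm{Gr}:\ ah\gamma(a)^{-1}\in L^+_{\xi_0}\}.$$
It is well defined by (D2) and (2.3.1). The group $H_{f'}$ acts on it by $b\cdot(h,[a])=(bh\gamma(b)^{-1},[ab^{-1}])$.

We use a tilde to denote pullback along the $H_f$-torsor $L^+_f\backslash L^{\le m}\to\mathrm{Gr}$. By (D1), $F$ maps $L^+_{\xi_0}/L^+_f$ to $Y$. So we have a morphism
$$\widetilde{\mathcal H}\to Y\times Y,\qquad(h,a)\mapsto\bigl(h,\ F(ah\gamma(a)^{-1})\bigr).$$
The preimage of the diagonal is $\mathcal S$, via $g=ah\gamma(a)^{-1}$. The morphism is equivariant for $H_f$, acting on $a$ as in (2.2.2) and on $Y$ through $F$.

Let $C$ be an invariant cycle of dimension $\dim Y+d$ on $\mathcal H_{\Bbbk}$, where $\Bbbk$ is $E$ or $\mathbf F$. Using the refined Gysin map of the diagonal of $Y$, we define
$$\operatorname{Tr}(C)=\Delta_Y^![\widetilde C]\in\mathrm{CH}_d(\mathcal W_\Bbbk).$$
Since $Y$ is smooth over $\mathcal O$,
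$$\operatorname{sp}\operatorname{Tr}(C)=\operatorname{Tr}(\operatorname{sp}C).\tag{3.1.1}$$

We also define $\operatorname{loc}(C)\in\mathrm{CH}^T_*(\mathrm{Gr}_\Bbbk)_{\rm loc}$ to be the Gysin restriction of $C\subset Y\times\mathrm{Gr}$ to a rational point $h$ of the fixed locus $Y^T$. This does not depend on $h$. Indeed, $Y^T$ is an open subset of an affine space, so every class on $Y^T\times\mathrm{Gr}$ is pulled back from $\mathrm{Gr}$. Taking $h=1$ shows that $\operatorname{loc}$ commutes with specialization.

### 3.2. The special fibre

**3.2.1. Proposition.** *The scheme $\mathcal H_{\mathbf F}$ has dimension at most $\dim Y+d$, and $\operatorname{loc}$ is injective on its cycles of that dimension.*

*Proof.* Let $\mathcal H^\lambda$ be the preimage of the Schubert cell $\mathrm{Gr}^\lambda$. It is a homogeneous bundle over $\mathrm{Gr}^\lambda$. By (D2) we have $\gamma(x)\equiv x\pmod{x^{c+1}}$, so $(x/\gamma(x))^\lambda\in L^+_{x^c}$. The fibre over $x^\lambda$ therefore consists of those $h\in L^+_{x^{c+1}}$ with $x^\lambda hx^{-\lambda}\in L^+_{x^c}$.

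Write $h$ as a product of a torus element and root elements. A root $\alpha$ imposes no condition if $\langle\alpha,\lambda\rangle\ge0$. Otherwise it imposes the vanishing of $|\langle\alpha,\lambda\rangle|-1$ coefficients. So the fibre is an affine space containing $Y^T$, of codimension
$$\sum_{\langle\alpha,\lambda\rangle<0}\bigl(|\langle\alpha,\lambda\rangle|-1\bigr)=\dim\mathrm{Gr}^\lambda-\dim\mathrm{Fl}_\lambda .$$
Thus $\mathcal H^\lambda$ is smooth and irreducible of dimension $\dim Y+\dim\mathrm{Fl}_\lambda$. The cycles of dimension $\dim Y+d$ are therefore spanned by the closures $D_\lambda$ of the $\mathcal H^\lambda$ with $\lambda$ regular.

The class $\operatorname{loc}(D_\lambda)$ is supported on the closure of $\mathrm{Gr}^\lambda$. Its coefficient at $x^\lambda$ is a quotient of two Euler classes. The numerator is that of the normal space to $\mathcal H^\lambda$ in $Y\times\mathrm{Gr}^\lambda$ at $(1,x^\lambda)$, and the denominator is that of the tangent space to $\mathrm{Gr}^\lambda$. All the weights involved are roots, so this coefficient is nonzero. By triangularity, the $\operatorname{loc}(D_\lambda)$ are linearly independent. ∎

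### 3.3. Cycles on the generic fibre

We have $\mathcal H_E=Y^{(0)}\times\mathcal H^{(1)}\times\mathcal H^{(2)}$. By (a) and (b) of Section 2.4, $\mathcal H^{(1)}_{\rm red}$ is isomorphic over $Y^{(1)}$ to a disjoint union of products $Y^{(1)}\times\mathrm{Fl}_\mu$. Let $C_\mu$ be the component indexed by $\mu$.

For $\mu$ regular, localization on the flag variety gives
$$[\mathrm{Fl}_\mu]=\delta^{-1}\sum_{w\in W}\operatorname{sgn}(w)[t^{w\mu}],\tag{3.3.1}$$
where $\delta=\pm\prod_{\alpha>0}\alpha$ does not depend on $\mu$.

We turn to the second leg. Here $Y^{(2)}$ is the full group of jets of $H$ modulo $\xi_2^{2m+1}$.

**3.3.2. Lemma.** *There is an invariant dense open subset $Y^\circ\subset Y^{(2)}$, meeting $T$, over which $\mathcal H^{(2)}$ is finite étale. The fibre over a point of $T\cap Y^\circ$ consists of the points $\xi_2^\nu$ of $\mathrm{Gr}^{(2)}$, for $\nu\in X$. The relative position is locally constant on this étale cover.*

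*Proof.* Fix a zero of $\xi_2$, with coordinate $t$ and $\gamma^p(t)=\kappa t$. Since $\gamma$ permutes the zeros cyclically, the orbit of $h$ is determined by the $\gamma^p$-conjugacy class of $h\gamma(h)\cdots\gamma^{p-1}(h)$ at the chosen zero. The fibre of $\mathcal H^{(2)}$ over $h$ is the fixed scheme of the corresponding twist of $\gamma^p$ on one factor of $\mathrm{Gr}^{(2)}$.

Let $Y^\circ$ be the locus where the constant term of this product is conjugate to an element $s\in T$ with $\alpha(s)\kappa^j\ne1$, for all roots $\alpha$ and all $j$ in a sufficiently large finite range. Successive approximation then conjugates the product to $s$.

The automorphism $(s,\kappa)$ has no invariants on the tangent spaces at the points $t^\nu$. Every component of its fixed scheme is projective and $T$-stable, and so contains some $t^\nu$. The fixed scheme therefore consists of the reduced points $t^\nu$.

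Thus $\mathcal H^{(2)}$ is proper over $Y^\circ$ with reduced finite fibres of constant cardinality, and so is finite étale. The same holds for its intersection with each Schubert variety, which gives the last assertion. ∎

For $z=\sum z_\nu e^\nu\in\mathbf Z[X]^W$, take the cycle on this cover which has multiplicity $z_\nu$ at the points of relative position $\nu$, and let $K_z$ be its closure. Computing at a point of $T\cap Y^\circ$ gives
$$\operatorname{loc}(K_z)=\sum_\nu z_\nu[\xi_2^\nu].\tag{3.3.3}$$
For $\mu$ regular dominant, put $C_{\mu,z}=Y^{(0)}\times C_\mu\times K_z$. This is an invariant cycle on $\mathcal H_E$ of dimension $\dim Y+d$.

**3.3.4. Proposition.** *If $A_\mu z^{(p)}=\sum_\lambda m_\lambda A_\lambda$, then $\operatorname{sp}C_{\mu,z}=\sum_\lambda m_\lambda\operatorname{sp}C_{\lambda,1}$ as cycles on $\mathcal H_{\mathbf F}$.*

*Proof.* By (3.3.1) and (3.3.3),
$$\operatorname{loc}(C_{\mu,z})=\delta^{-1}\sum_{w,\nu}\operatorname{sgn}(w)z_\nu[\xi_1^{w\mu}\xi_2^\nu].$$
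The point $\xi_1^{w\mu}\xi_2^\nu$ specializes to $x^{w\mu+p\nu}$. Writing $e^\lambda$ for $[x^\lambda]$, we get $\operatorname{loc}(\operatorname{sp}C_{\mu,z})=\delta^{-1}A_\mu z^{(p)}$. The two sides of the asserted identity therefore have the same image under $\operatorname{loc}$, and Proposition 3.2.1 applies. ∎

### 3.4. Traces in characteristic zero

**3.4.1. Proposition.** *Write $A_\mu\theta^{-1}(z)=\sum_\lambda n_\lambda A_\lambda$. There is a class $\beta^\sharp\in\mathrm{CH}_d(\mathcal W^\sharp_E)$ with*
$$\mathrm{pr}_{1*}\beta^\sharp=\operatorname{Tr}(C_{\mu,z}),\qquad \mathrm{pr}_{2*}\beta^\sharp=\sum_\lambda n_\lambda[\mathcal W^\lambda_E].$$

*Proof.* The refined class $\operatorname{Tr}(C_{\mu,z})$ is supported on finitely many $\mathcal W^{\mu,\lambda}$, with $\lambda$ bounded in terms of $\mu$ and $z$ alone. Let $\beta^\sharp$ be its image under the section of Proposition 2.4.1. For dimension reasons, $\mathrm{pr}_{2*}\beta^\sharp$ is a combination of the $[\mathcal W^\lambda_E]$ with $\lambda$ regular. It remains to compute the coefficients.

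We apply the Gysin maps for the diagonals of $Y^{(0)}$, $Y^{(1)}$ and $Y^{(2)}$ in turn. The first two equations involve only the factors at $\xi_0$ and $\xi_1$. By (a) of Section 2.4 and the smoothness of $C_\mu\to Y^{(1)}$, the quotient of their solution scheme by $H_f^{(0)}\times H_f^{(1)}$ is $[(H\times\mathrm{Fl}_\mu)/H]$. This is smooth of the expected dimension $d$, so these two intersections are transverse.

The third Gysin map is then the refined pullback of $K_z$ along the map $a_1\mapsto F(a_1\gamma(a_1)^{-1})\in Y^{(2)}$. This map does not involve $a_0$. Hence the pullback of $\operatorname{Tr}(C_{\mu,z})$ to the smooth cover $H\times\mathrm{Fl}_\mu\times\coprod_\lambda\mathrm{Fl}_\lambda$ has the form $[H]\times\beta$. The map is also unchanged when $a_1$ is multiplied on the right by a constant, so $\beta$ is naturally $T$-equivariant.

Over the fixed point $t^{w\mu}\in\mathrm{Fl}_\mu$ we may take $a_1=t^{w\mu}$. Its image in $Y^{(2)}$ lies in $T$, and $T$ acts on the fibre of $\mathcal H^{(2)}$ there through $\theta$. By (3.3.3), the restriction of $\beta$ to this fibre is $\sum_\nu z_\nu[\xi_2^\nu]$. The point $a_2=\xi_2^\nu$ corresponds to $y'=t^{w\mu+\theta^{-1}\nu}$. Localizing on $\mathrm{Fl}_\mu$, we obtain
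$$\beta=\delta^{-1}\sum_{w,\nu}\operatorname{sgn}(w)z_\nu\,[(t^{w\mu},\,t^{w\mu+\theta^{-1}\nu})].$$
By (3.3.1), the pushforward of $\beta$ to $\coprod_\lambda\mathrm{Fl}_\lambda$ is $\sum_\lambda n_\lambda[\mathrm{Fl}_\lambda]$, as required. ∎

## 4. The dimension of $\mathcal X_{\rm red}$

In this section we bound $\dim\mathcal X_{\rm red}$ by counting points. Here $K/\mathbf Q_p$ may be any finite extension, of degree $n$. The group $H$ is the dual group of an unramified group over $K$, and is regarded as a group over $\overline{\mathbf F}$. We assume throughout that $p\nmid r|W|$. In particular $p$ is very good for $H$, so $[\mathfrak h,\mathfrak h]$ has a nondegenerate invariant form, and centralizers of nilpotent elements are smooth [Jan04, §2].

**4.0.1. Theorem.** *As $\mathbf F'$ runs over the finite extensions of $\mathbf F$, the number of parameters $G_K\to{}^LG(\mathbf F')$ is $O(|\mathbf F'|^{\dim H+n\dim H/B})$.*

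We stratify the parameters in the manner of Kempf [Kem78] and Hesselink [Hes78], and bound each stratum by its tangent space.

### 4.1. The strata

**4.1.1. Lemma.** *The image of a parameter $\rho$ over $\overline{\mathbf F}$ has the form $\Sigma_p\rtimes\Sigma_0$, where $\Sigma_p\subset H$ is a $p$-group and $\Sigma_0$ has order prime to $p$.*

*Proof.* The image of inertia is $P\rtimes\langle\tau\rangle\subset H$, with $P$ a $p$-group and $\tau$ of order prime to $p$. By the Frattini argument, the image of some Frobenius element normalizes $\langle\tau\rangle$. Write this image as $su$, with commuting factors of order prime to $p$ and of $p$-power order.

Since $p\nmid r$, we have $u\in H$. Since $N_H(\langle\tau\rangle)/Z_H(\tau)$ is a subquotient of $W$, the element $u$ centralizes $\tau$. Take $\Sigma_p=P\langle u\rangle$ and $\Sigma_0=\langle\tau,s\rangle$. ∎

Let $\rho_0$ be the composite of $\rho$ with the projection to $\Sigma_0$. It is a tame parameter, determined by a pair $(\tau,s)$. The tame relation leaves finitely many conjugacy classes for $\tau$. For fixed $\tau$, the element $s$ lies in finitely many cosets of $Z_H(\tau)^\circ$. If $s_1$ is a semisimple element of such a coset, then every semisimple element of the coset is $Z_H(\tau)^\circ$-conjugate into $s_1S_0$, where $S_0$ is a maximal torus of $Z_H(\tau,s_1)$ [Lus03, 1.14].

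So there are finitely many pairs $(\rho_1,S_0)$ such that, after conjugation,
$$\rho_0=\rho_1\cdot\mathrm{ur}(t)\quad\text{for some }t\in S_0(\overline{\mathbf F}).\tag{4.1.2}$$
Here $\mathrm{ur}(t)$ is the unramified character sending Frobenius to $t$. The torus $S_0$ is maximal in $Z_H(\rho_0)$ for every $t$, because a torus containing $S_0$ commutes with $t$.

Fix a norm on $X$ coming from a rational inner product invariant under $W$ and $\theta$. For a rational cocharacter $\lambda$ and an interval $I$, let $\mathfrak h_I$ be the sum of the $\lambda$-weight spaces with weights in $I$. Let $U_\lambda$ be the unipotent group generated by the root subgroups with $\langle\alpha,\lambda\rangle\ge1$.

By [BT71], $\Sigma_p$ lies in the unipotent radical of a parabolic subgroup normalized by $\Sigma_0$. Since $|\Sigma_0|$ is prime to $p$, it also normalizes a Levi factor. So $\Sigma_p\subset U_\lambda$ for some rational cocharacter $\lambda$ of $Z_H(\Sigma_0)$.

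We choose such a $\lambda$ *of minimal norm*, and conjugate it into $S_0$. The minimum exists, and there are only finitely many possibilities for $\lambda$. Indeed, $\lambda$ is the point closest to the origin in one of the finitely many polyhedra defined by requiring a set of weights of $S_0$ on $\mathfrak h$ to be at least $1$.

Write $U=U_\lambda$ and $\mathfrak u=\mathfrak h_{\ge1}$. Let $\omega$ be the mod $p$ cyclotomic character. Let $\mathfrak a$ be the $\omega$-eigenspace of $\rho_0$ on $\mathfrak h_{[1,2)}$, and let $S\subset S_0$ be the subgroup acting trivially on $\mathfrak a$.

### 4.2. A bound for $H^2$

**4.2.1. Proposition.** *If $G_K$ acts on $\mathfrak u$ through $\rho$, then $\dim H^2(G_K,\mathfrak u)\le\dim\mathfrak a$.*

*Proof.* By Tate duality, $H^2(G_K,\mathfrak u)$ is dual to the $\omega^{-1}$-eigenspace of $\rho$ on $\mathfrak h/\mathfrak h_{>-1}$. It suffices to show that this eigenspace lies in $\mathfrak h_{>-2}/\mathfrak h_{>-1}$, on which $U$ acts trivially.

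Suppose instead that some eigenvector has lowest component $e\ne0$ of weight $-j\le-2$. Then $\rho_0$ acts on $e$ by $\omega^{-1}$. So $\omega$ factors through $\Sigma_0$, and $\Sigma_p$ fixes the eigenvector. Let $v\in\mathfrak h_1$ be the weight one component of an element of $\Sigma_p\subset U$. Looking at weight $1-j\le-1$, we find that $[v,e]=0$.

The element $e$ is nilpotent. By [Kem78], the rational cocharacters $\nu$ of minimal norm for which $e$ has weights at least $1$ all define the same parabolic subgroup $P_\nu$. They form a torsor under its unipotent radical, and $Z_H(e)\subset P_\nu$. The group generated by $\Sigma_0$ and the image of $\lambda$ is linearly reductive and preserves the line through $e$. We may therefore choose $\nu$ to commute with it.

Since $Z_H(e)$ is smooth, each $v$ as above lies in $\operatorname{Lie}P_\nu$. Hence $\Sigma_p\subset U_{\lambda+\epsilon\nu}$ for small rational $\epsilon>0$.

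On the other hand, $e$ has weight $1$ for $-\lambda/j$. The minimality of $\nu$ and convexity give $(\nu,-\lambda/j)\ge\|\nu\|^2>0$. So $\|\lambda+\epsilon\nu\|<\|\lambda\|$ for small $\epsilon>0$, contrary to the choice of $\lambda$. ∎

### 4.3. An inequality

**4.3.1. Lemma.** *Let $\mathfrak n\subset M_N(\mathbf C)$ be a subspace consisting of nilpotent matrices. There is $v\in\mathfrak n$ such that $y\mapsto[v,y^*]$ is injective on $\mathfrak n$.*

*Proof.* We may assume $\mathfrak n\ne0$. Use the Hermitian form $\operatorname{tr}(ab^*)$, and let $v$ minimize $\|[v,v^*]\|^2$ on the unit sphere of $\mathfrak n$. The minimum $M$ is positive, since a nonzero nilpotent matrix is not normal.

Suppose that $[v,y^*]=0$ with $y\ne0$. We may assume $\operatorname{Re}\langle v,y\rangle\ge0$. For $v_\epsilon=v+\epsilon y$ with $\epsilon>0$, we have $[v_\epsilon,v_\epsilon^*]=[v,v^*]+\epsilon^2[y,y^*]$. The Jacobi identity gives
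$$\langle[v,v^*],[y,y^*]\rangle=\|[v,y^*]\|^2-\|[v,y]\|^2\le0 .$$
So $\|[v_\epsilon,v_\epsilon^*]\|^2\le M+O(\epsilon^4)$, whereas $\|v_\epsilon\|^4\ge1+2\epsilon^2\|y\|^2$. For small $\epsilon$ this contradicts the minimality of $M$. ∎

**4.3.2. Corollary.** *We have $\dim\mathfrak a+\dim S\le\dim\mathfrak h_{(-1,1)}^{\Sigma_0}$.*

*Proof.* This is clear if $\mathfrak a=0$. Otherwise $\omega$ is a character of $\Sigma_0$. The homomorphism $\Sigma_0\times S_0\to{}^LG$ lifts to the Witt vectors, because its source is linearly reductive. Lifting preserves the dimensions in question, so we may work over $\mathbf C$.

Choose a faithful representation in which $\mathfrak h$ is stable under $*$, and in which $\Sigma_0$ and the maximal compact subgroup of $S_0$ are unitary. For $v,y\in\mathfrak a$, the bracket $[v,y^*]$ lies in $\mathfrak h_{(-1,1)}^{\Sigma_0}$. It is orthogonal to $\operatorname{Lie}S\subset\mathfrak h_0^{\Sigma_0}$, because $S$ centralizes $v$. Now apply Lemma 4.3.1 to $\mathfrak a$. ∎

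### 4.4. Counting parameters

*Proof of Theorem 4.0.1.* Fix $\rho_0$ and $\lambda$. The parameters which agree with $\rho_0$ modulo $U$ form a scheme of $U$-valued cocycles. Evaluation on a finite set of topological generators of $G_K$ embeds it in a power of $U$. By the Euler characteristic formula, its tangent space at $\rho$ has dimension $(n+1)\dim\mathfrak u+\dim H^2(G_K,\mathfrak u)$.

Let $\Omega$ be the open subset where $\dim H^2(G_K,\mathfrak u)\le\dim\mathfrak a$. By Proposition 4.2.1, it contains all the parameters to which we attached $(\rho_0,\lambda)$. It is stable under conjugation by $U\cdot(Z_H(\Sigma_0)^\circ\cap P_\lambda)$, a group of dimension $\dim\mathfrak u+\dim\mathfrak h_{[0,1)}^{\Sigma_0}$. Using Corollary 4.3.2, the set $H\cdot\Omega$ of conjugates satisfies
$$\begin{aligned}\dim H\cdot\Omega-\dim H&\le n\dim\mathfrak u+\dim\mathfrak a-\dim\mathfrak h_{[0,1)}^{\Sigma_0}\\&\le n\dim\mathfrak h_{\ge1}+\dim\mathfrak h^{\Sigma_0}_{(0,1)}-\dim S\\&\le n\dim H/B-\dim S.\end{aligned}$$

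The cocycle equations are homogeneous for $\lambda$, whose weights on $U$ are positive. So their degrees are bounded independently of the element $t$ in (4.1.2). By Bézout's theorem, the closure of $H\cdot\Omega$ has bounded degree. It therefore has $O(|\mathbf F'|^{\dim H+n\dim H/B-\dim S})$ points over $\mathbf F'$, uniformly in $t$.

It remains to count the possible $t$. As $t$ varies, $\mathfrak a$ takes finitely many values, and the $t$ giving a fixed value lie in one coset of $S$. If $\rho$ is defined over $\mathbf F'$, then so is $\rho_0$. Hence so is the characteristic polynomial of $s_1t$ in a faithful representation. This polynomial is a quasi-finite function of $t$, so there are $O(|\mathbf F'|^{\dim S})$ possibilities for $t$. Summing over the finitely many choices of $(\rho_1,S_0,\lambda,\mathfrak a)$ proves the theorem. ∎

**4.4.1. Corollary.** *In the setting of Section 1.2, if $p\nmid r|W|$ or $G=\mathrm{GL}_n$, then $\dim\mathcal X_{\rm red}=d$.*

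*Proof.* By Lemma 2.2.3 and Lang's theorem, the groupoid $\mathcal X_{\rm red}(\mathbf F')$ has cardinality equal to the number of parameters over $\mathbf F'$ divided by $|H(\mathbf F')|$. By the Lang–Weil estimates these cardinalities determine the dimension. So $\dim\mathcal X_{\rm red}\le d$, by Theorem 4.0.1 in the first case and by [EG23, Thm. 1.2.1] in the second. There are crystalline parameters with values in $T\rtimes\langle\theta\rangle$ of every Hodge type, so $Z(\mu)\ne0$ and equality holds. ∎

## 5. The Breuil–Mézard conjecture

We now return to the convention $K=\mathbf Q_p$, and combine the results of the previous sections.

### 5.1. The Adams relation

Define a linear map $\mathcal Z$ from $\mathbf Z[X]^{\rm sgn}$ to the group of $d$-dimensional cycles on $\mathcal X_{\rm red}$ by $\mathcal Z(A_\mu)=Z(\mu)$. For $z\in\mathbf Z[X]^W$, put $\psi(z)=\theta(z)^{(p)}$.

**5.1.1. Theorem.** *Suppose that $\dim\mathcal X_{\rm red}\le d$. Then $\mathcal Z(A\psi(z))=\mathcal Z(Az)$ for all $A\in\mathbf Z[X]^{\rm sgn}$ and all $z\in\mathbf Z[X]^W$.*

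*Proof.* We first note that $\pi_*$ is defined on $\mathrm{CH}_d(\mathcal W_{\mathbf F})$, with values in cycles. The proper morphism $\mathcal W_{\mathbf F}\to\mathcal X$ factors through an algebraic thickening of $\mathcal X_{\rm red}$. On a smooth chart of this thickening, the pushforward of a class has dimension at least that of the chart. It is therefore a well-defined cycle, and these cycles descend.

By (3.1.1), Proposition 3.4.1 and (2.3.5), we have
$$\pi_*\operatorname{Tr}(\operatorname{sp}C_{\mu,z})=\pi_*\mathrm{pr}_{1*}\operatorname{sp}\beta^\sharp=\pi_*\mathrm{pr}_{2*}\operatorname{sp}\beta^\sharp=\mathcal Z(A_\mu\theta^{-1}(z)).$$
In particular $\pi_*\operatorname{Tr}(\operatorname{sp}C_{\lambda,1})=Z(\lambda)$. Applying $\pi_*\operatorname{Tr}$ to the identity of Proposition 3.3.4 now gives
$$\mathcal Z(A_\mu\theta^{-1}(z))=\mathcal Z(A_\mu z^{(p)}).$$
Replacing $z$ by $\theta(z)$ proves the theorem. ∎

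### 5.2. The cycles $Z_\sigma$

We regard $\mathbf Z[X]^W$ as the ring of characters of $G$. Reduction modulo $p$ defines a homomorphism from it to the Grothendieck ring $\mathcal R$ of $\overline{\mathbf F}_p$-representations of $G(\mathbf F_p)$. Let $I\subset\mathbf Z[X]^W$ be the ideal generated by the elements $\psi(z)-z$.

**5.2.1. Lemma.** *Every element of the kernel of $\mathbf Z[X]^W\to\mathcal R$ has a nonzero multiple in $I$.*

*Proof.* Let $T'=\operatorname{Spec}\mathbf C[X]$. The ideal $I\otimes\mathbf C$ defines the fixed scheme of $\psi$ on $T'/W$. A fixed point is represented by some $t\in T'$ with $\psi(t)=wt$ for some $w\in W$.

The completed local ring of $T'/W$ at this point is the ring of $W_t$-invariant power series on $\operatorname{Lie}T'$. On the terms of degree $j$, the map $\psi$ has eigenvalues of absolute value $p^j$. So the fixed scheme is reduced.

The determinant of $p\theta-w$ on $X$ is prime to $p$, so $t$ has finite order prime to $p$. Thus $t$ is the Teichmüller lift of a semisimple element of $G(\overline{\mathbf F}_p)$ whose conjugacy class is stable under Frobenius. By Lang's theorem this class meets $G(\mathbf F_p)$.

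If $z$ maps to zero in $\mathcal R$, then its Brauer character vanishes, and so $z(t)=0$ for every such $t$. Hence $z\in I\otimes\mathbf C$, and so $z\in I\otimes\mathbf Q$. ∎

**5.2.2. Theorem.** *Suppose that the derived group of $G$ is simply connected and that $\dim\mathcal X_{\rm red}\le d$. There are unique cycles $Z_\sigma$ with $Z(\mu)=\sum_\sigma n_\sigma(\mu)Z_\sigma$ for all regular $\mu$. In particular, Theorem 1.2.1 holds.*

*Proof.* By the Weyl character formula, the homomorphism $z\mapsto\mathcal Z(A_\eta z)$ takes the character of $V_{\mu-\eta}$ to $Z(\mu)$. By Theorem 5.1.1 it kills $I$. The group of cycles is torsion free, so by Lemma 5.2.1 it kills the kernel of $\mathbf Z[X]^W\to\mathcal R$.

Every Serre weight is the restriction of an algebraic representation [Her09, Appendix], so $\mathbf Z[X]^W\to\mathcal R$ is surjective. Our homomorphism therefore factors uniquely through $\mathcal R$, and we let $Z_\sigma$ be the image of $[\sigma]$. The last sentence follows from Corollary 4.4.1. ∎

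**5.2.3. Remark.** The proof gives a formula for $Z_\sigma$. If $\sigma$ is the restriction of a simple algebraic representation with character $\sum_\lambda c_\lambda\operatorname{ch}V_\lambda$, then $Z_\sigma=\sum_\lambda c_\lambda Z(\lambda+\eta)$.
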